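\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ddb}{i\partial\bar{\partial}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
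\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\numberwithin{equation}{section}

\begin{document}
\title[Shrinking solitons whose compact subvarieties are curves]
{On shrinking K\"ahler-Ricci solitons whose compact subvarieties are curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete shrinking gradient K\"ahler-Ricci solitons that contain no compact analytic subset of dimension greater than one. There is no assumption on the dimension, the curvature, or the symmetry. Up to a flat factor there are five non-flat examples. Two of them are new: they are non-toric, have complex dimension three and four, and live on conic bundles with a double line. We then determine the blow-up limits of Type I K\"ahler-Ricci flows whose limiting contraction has fibres of dimension at most one.
\end{abstract}
\maketitle

\section{Introduction}

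\subsection{Overview}
A \emph{shrinking gradient K\"ahler-Ricci soliton}, or \emph{shrinker}, is a triple $(M,g,X)$ in which $g$ is a complete K\"ahler metric on a connected complex manifold $M$, the vector field $X=\nabla^gf$ is real holomorphic, and the K\"ahler and Ricci forms of $g$ satisfy
\begin{equation}\label{soliton}
\rho_\omega+\ddb f=\omega.
\end{equation}
Shrinkers are the blow-up limits of Type I singularities of the K\"ahler-Ricci flow \cite{Nab,EMT}. All dimensions below are complex.

The non-compact shrinkers of dimension two are known. Conlon-Deruelle-Sun \cite{CDS} showed that if the scalar curvature decays, then the shrinker is flat $\C^2$ or the Feldman-Ilmanen-Knopf soliton \cite{FIK} on $\Bl_0\C^2$. Cifarelli-Conlon-Deruelle \cite[Theorem A]{CCD} proved that if it is bounded but does not decay, then $M$ is $\C\times\P^1$ or its one-point blowup $\Bl_p(\C\times\P^1)$. A shrinker on the last manifold was found in \cite{BCCD}, and Li-Wang \cite{LW} removed the curvature hypothesis.

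In higher dimensions, Sun-Zhang \cite{SZ} proved that every shrinker is a Fano fibration over an affine cone, and Esparza-Zhang \cite{EZ} proved that a complex manifold carries at most one shrinker up to biholomorphism. What remains is to decide which manifolds occur. Cifarelli-Conlon-Deruelle \cite{CCD26} recently did so for asymptotically conical threefolds, by means of an existence criterion on resolutions of K\"ahler cones. There are also existence theorems for classes of toric manifolds and $\mathbf{G}$-manifolds, due to Wang-Zhu \cite{WZ26} and, in the toric case, to Collins-Huang-Tong-Xu (see the accounts in \cite{CCD26,WZ26}).

A non-compact surface has no compact analytic subset of dimension greater than one. We show that this property alone permits a complete classification in every dimension. Besides products, two new manifolds appear. They are neither toric nor resolutions of cones, and most of the paper is spent constructing shrinkers on them.

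\subsection{Main results}
Let $V_3=\langle y^2,z^2\rangle$ and $V_4=\langle y^2,yz,z^2\rangle$ be spaces of binary quadratic forms. For $n=3,4$, define
\[
Q_n:=\{(q,[x:y:z])\in V_n\times\P^2\;|\;x^2=q(y,z)\}.
\]
This is a smooth $n$-fold, and a conic bundle over $V_n$ whose fibre over the origin is a double line.

\begin{mtheorem}[Holomorphic classification]\label{A}
Let $(M,g,X)$ be a shrinker of dimension $n\geq2$ that contains no compact analytic subset of dimension greater than one. Then $M$ is biholomorphic to exactly one of
\begin{equation}\label{list}
\begin{gathered}
\C^n,\qquad \Bl_0\C^2\times\C^{n-2},\qquad \P^1\times\C^{n-1},\qquad \Bl_p(\C\times\P^1)\times\C^{n-2},\\
Q_3\times\C^{n-3}\quad(n\geq3),\qquad Q_4\times\C^{n-4}\quad(n\geq4).
\end{gathered}
\end{equation}
\end{mtheorem}

\begin{mtheorem}[Existence]\label{B}
Both $Q_3$ and $Q_4$ admit a complete shrinking gradient K\"ahler-Ricci soliton. The flow of its soliton vector field for time $c$ is
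\[
(q,[x:y:z])\mapsto(e^{\tau c}q,[e^{\tau c/2}x:y:z]),
\]
where $\tau=\frac43$ on $Q_3$ and $\tau=\frac65$ on $Q_4$.
\end{mtheorem}

Products of shrinkers are shrinkers, so these results, \cite{FIK,BCCD}, and the uniqueness theorem of \cite{EZ} give the following.

\begin{mcorollary}[Metric classification]\label{C}
Each manifold in \eqref{list} carries exactly one shrinker up to pullback by biholomorphism, and these are all of the shrinkers satisfying the hypothesis of Theorem \ref{A}. There are four if $n=2$, five if $n=3$, and six for every $n\geq4$.
\end{mcorollary}

For $n=2$ this is the classification recalled above, including \cite[Theorem A]{CCD}. For $n=3$, the list meets that of \cite{CCD26} only in $\C^3$.

To prove Theorem \ref{A}, we apply the theory of contractions with one-dimensional fibres to the fibration of \cite{SZ} and put its equation in normal form. This leaves infinitely many candidates with a double line. We exclude all but two by playing a Futaki-type identity against a lower bound on the weights of holomorphic functions, an analogue of the Lichnerowicz obstruction of \cite{GMSY}.

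For Theorem \ref{B}, we compactify finite quotients of $Q_n$ to Fano orbifolds, solve the soliton equation on them, and pass to a limit. An exhaustion by compact singular solitons was used in the toric setting in \cite{WZ26}, where the equation becomes a real Monge-Amp\`ere equation. That reduction is not available here. We instead take the Legendre transform along a single circle action (cf.~\cite{Kis,BWN}), which turns a potential into a family of potentials on $\P^1\times\P^{n-2}$. Each of these satisfies a Moser-Trudinger inequality, which we prove by an equivariant form of the quantisation method of K.~Zhang \cite{Zha}, itself based on \cite{FO}. The reciprocals of the exponents in these inequalities have average less than one, and this gives estimates independent of the orbifold. Completeness then follows from the sign of the scalar curvature, so no model at infinity is needed.

\subsubsection{Application to the K\"ahler-Ricci flow}
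A solution of $\partial_t\omega=-\rho_\omega$ on $M\times[0,T)$, $T<\infty$, is of \emph{Type I} if $(T-t)|\mathrm{Rm}|$ is bounded. A point $x$ is a \emph{Type I singular point} if $(T-t_j)|\mathrm{Rm}|(x_j,t_j)\geq c>0$ for some $(x_j,t_j)\to(x,T)$. For such a point and any $\lambda_j\to\infty$, the flows $g_j(t)=\lambda_jg(T+t/\lambda_j)$, based at $x$, subconverge smoothly to the flow of a non-flat shrinker \cite{Nab,EMT}. We call it a \emph{blow-up limit at $x$}.

\begin{mtheorem}[Blow-up limits]\label{D}
Let $(M,g(t))_{t\in[0,T)}$ be a Type I K\"ahler-Ricci flow on a compact manifold of dimension $n\geq2$. Suppose that $[\omega(0)]-2\pi Tc_1(M)=\pi^*[\omega_Y]$, where $\pi$ is a holomorphic map onto a compact K\"ahler manifold $(Y,\omega_Y)$ with connected fibres of dimension at most one. Let $N$ be a blow-up limit at a Type I singular point $x$.
\begin{enumerate}
\item $N$ is the shrinker on $\Bl_0\C^2\times\C^{n-2}$ if and only if $\lim_{t\to T^-}\vol_{g(t)}(M)>0$.
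\item If $\pi$ is a conic bundle, then the fibre $F$ through $x$ determines $N$ as follows, where $\cN$ is the normal bundle of $F_{\mathrm{red}}$.
\end{enumerate}
\begin{center}\upshape
\begin{tabular}{l|l}
$F$ & $N$\\ \hline
smooth conic & $\P^1\times\C^{n-1}$\\
pair of lines & $\Bl_p(\C\times\P^1)\times\C^{n-2}$\\
double line with $H^1(\cN)\neq0$ & $Q_3\times\C^{n-3}$\\
double line with $H^1(\cN)=0$ & $Q_4\times\C^{n-4}$
\end{tabular}
\end{center}
\end{mtheorem}

If $M$ is projective and $[\omega(0)]/2\pi$ is rational, then the base point free theorem supplies $\pi$. Once its fibres have dimension at most one, Theorem \ref{ando} shows that $Y$ is smooth and that $\pi$ is a conic bundle whenever the volume collapses.

Part (i) extends the form of the Feldman-Ilmanen-Knopf conjecture proved for surfaces in \cite[Theorem B]{CCD}. Type I flows contracting a divisor to a smooth point are treated in \cite{XZa}, and $\P^1$-bundles are treated without a Type I hypothesis in \cite{JS}. On surfaces that hypothesis is now known to be automatic \cite{CHM,CCHZ,XZb}. We do not remove it here. Nor do we prove that the solitons of Theorem \ref{B} have bounded curvature, or that Type I flows as in the last two rows of the table exist.

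\subsection{Outline of paper}
Section \ref{prelim} states the results that we quote. Theorems \ref{A}, \ref{B}, and \ref{D} are proved in Sections \ref{proofA}, \ref{proofB}, and \ref{proofD} respectively. Section \ref{proofB} does not use the structure theory of non-compact shrinkers.

\section{Preliminaries}\label{prelim}

\subsection{Shrinking K\"ahler-Ricci solitons}
Write $\Delta=\tr_\omega\ddb$ and $\Delta_f=\Delta-\frac12X$, and normalise $f$ by $\Delta_ff=-f$. The scalar curvature $\tr_\omega\rho_\omega=f+n-|\partial f|^2$ is non-negative. On a non-compact shrinker, $f$ grows quadratically and the volume grows at most polynomially \cite{CZ}. Integration by parts therefore gives
\begin{equation}\label{futaki}
\int_Mfe^{-f}\omega^n=0.
\end{equation}
A holomorphic function or tensor $h$ is \emph{homogeneous of weight $w(h)$} if $\mathcal{L}_Xh=w(h)h$.

\begin{theorem}\label{known}
Let $(M,g,X)$ be a non-compact shrinker.
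\begin{enumerate}
\item \cite[Theorem 3.1]{SZ} $M$ is quasi-projective, $X$ is generated by an algebraic torus action, and there is an equivariant projective morphism $\pi:M\to Y$ onto a normal affine variety with $\pi_*\cO_M=\cO_Y$ and $-K_M$ $\pi$-ample. The ring $\C[Y]$ is graded by weight, and its non-constant homogeneous elements have positive weight.
\item \cite[Section 4]{LZ}, \cite[Section 2.1]{EZ} If $h$ is a homogeneous holomorphic function, then $|\partial h|$ is bounded by a polynomial in $f$.
\item \cite[Theorem 1.2]{EZ} Any other shrinker on the complex manifold $M$ is the pullback of $(g,X)$ by a biholomorphism.
\end{enumerate}
\end{theorem}

The next bound is a form of the standard spectral gap on a shrinker.

\begin{lemma}\label{gap}
A non-constant homogeneous $h\in\C[Y]$ has $w(h)\geq1$.
\end{lemma}
\begin{proof}
The Bochner formula and \eqref{soliton} give $\Delta_f|\partial h|^2=|\nabla\partial h|^2+(1-w(h))|\partial h|^2$. Hence $\Delta_f\log|\partial h|^2\geq1-w(h)$ where $\partial h\neq0$. For $\eps>0$, the function $\log|\partial h|^2-\eps f$ attains a maximum by Theorem \ref{known}(ii). There $0\geq1-w(h)+\eps f\geq1-w(h)-\eps n$. Let $\eps\to0$.
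\end{proof}

\subsection{Conic bundles}
A proper map $\pi:M\to Y$ of manifolds is a \emph{conic bundle} if $\pi_*\cO(-K_M)$ is locally free of rank three and embeds $M$ in the associated $\P^2$-bundle as a flat family of conics.

\begin{theorem}[{\cite{And}, \cite[Theorem 1.2]{Wis}, \cite[Theorem 4.1]{AW}}]\label{ando}
Let $\pi:M\to Y$ be a projective morphism from a smooth quasi-projective variety onto a normal variety. Suppose that $-K_M$ is $\pi$-ample and that the fibres are connected of dimension at most one. Then $Y$ is smooth, and $\pi$ is an isomorphism, the blowup of a smooth subvariety of codimension two, or a conic bundle.
\end{theorem}

Near a pair of lines, a conic bundle has equation $xy=hz^2$ with $h$ a function on the base. Smoothness of $M$ forces $dh\neq0$, and each line has normal bundle $\cO(-1)\oplus\cO^{n-2}$.

Near a double line, the equation is $x^2=q_\zeta(y,z)$ with $\zeta\in\C^{n-1}$ and $q_0=0$. Smoothness means that the binary quadratics in the image of $dq|_0$ have no common root, so $dq|_0$ has rank two or three. The reduced line has normal bundle $\cO(1)\oplus\ker(dq|_0:\cO^{n-1}\to\cO(2))$, which in these two cases is respectively
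\begin{equation}\label{normal}
\cO(1)\oplus\cO(-2)\oplus\cO^{n-3}\qquad\text{and}\qquad\cO(1)\oplus\cO(-1)^2\oplus\cO^{n-4}.
\end{equation}
All double lines of $Q_3\times\C^{n-3}$ are of the first kind, and all those of $Q_4\times\C^{n-4}$ are of the second. The manifolds in \eqref{list} are thus distinguished by their compact curves.

\begin{remark}
The manifold $Q_n$ is not toric. A compact $n$-torus acting effectively would descend to $V_n\cong\C^{n-1}$ and fix the origin, so a subcircle would act trivially on $V_n$. Its weights on $\pi_*\cO(-K)$ are constant, hence equal to their values $-w,0,w$ on a smooth conic. The equation would then locally be $h_1x_0^2=h_2x_+x_-$, with discriminant $h_1h_2^2$. The discriminant of $Q_n$ is reduced, so $h_2$ would be a unit and no fibre would be a double line.
\end{remark}

\subsection{Berman's inequality}
On a compact K\"ahler manifold $(S,\theta)$ of dimension $m$, the energy of a bounded $\theta$-plurisubharmonic ($\theta$-psh) function is
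\[
E_\theta(u)=\frac{1}{(m+1)\int_S\theta^m}\sum_{l=0}^m\int_Su\,(\theta+\ddb u)^l\wedge\theta^{m-l}.
\]
It is increasing and concave, with derivative $(\theta+\ddb u)^m/\int_S\theta^m$; see \cite{GZ}.

\begin{theorem}[\cite{Ber}]\label{berman}
Let $\theta$ be the curvature of a positive hermitian line bundle $\mathcal{L}\to S$ that is homogeneous under a compact group acting transitively on $S$. Let $\mu_0$ be the invariant probability measure and let $\sigma_1,\dots,\sigma_N$ be an $L^2(\mu_0)$-orthonormal basis of $H^0(S,K_S+\mathcal{L})\neq0$. Then every continuous $\theta$-psh function $u$ satisfies
\[
\frac1N\log\det\left(\int_S\langle\sigma_a,\sigma_b\rangle e^{-u}d\mu_0\right)\leq-E_\theta(u).
\]
\end{theorem}

We recall the reason. One may assume that $u$ is a smooth K\"ahler potential. Along the geodesic from $0$ to $u$, the right side is affine and the left side is concave by \cite{Bern}. The two sides have the same initial value, and the same initial derivative because $\sum|\sigma_a|^2\equiv N$.

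\subsection{The continuity path}
Let $(Z,\omega)$ be a compact K\"ahler orbifold and let $\Omega_Z$ be a volume form with Ricci form $\omega$. Let $\xi$ be a real holomorphic vector field with $J\xi$ Killing and $\mathcal{L}_\xi\omega=\ddb\theta$, where $\int e^{-\theta}\omega^n=\int\Omega_Z$. Consider the $J\xi$-invariant K\"ahler potentials $v$ with
\begin{equation}\label{path}
e^{-\theta-\xi\cdot v}(\omega+\ddb v)^n=e^{-rv}\Omega_Z,\qquad r\in[0,1].
\end{equation}

\begin{theorem}[\cite{Zhu,TZ}; for orbifolds see \cite{ShZ}]\label{TZ}
There is a unique maximal smooth family of solutions $v_r$, $r\in[0,r_*)$, with $0<r_*\leq1$. If $\sup|v_r|$ stays bounded as $r\to r_*$, then $r_*=1$ and $v_r$ subconverges smoothly to a solution with $r=1$.
\end{theorem}

The proof uses the maximum principle, integration by parts, and elliptic estimates, which hold unchanged on orbifolds. By uniqueness, $v_r$ inherits every symmetry of the data.

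\section{Proof of Theorem \ref{A}}\label{proofA}

The hypothesis implies that $M$ is non-compact and that the map $\pi:M\to Y$ of Theorem \ref{known}(i) has fibres of dimension at most one. So Theorem \ref{ando} applies. Let $\mathfrak{m}\subset\C[Y]$ be the ideal spanned by the elements of positive weight and let $0\in Y$ be the point it defines. Since $Y$ is smooth at $0$, the graded Nakayama lemma shows that $\C[Y]$ is the polynomial ring on any homogeneous lift of a basis of $\mathfrak{m}/\mathfrak{m}^2$. In particular, homogeneous elements of $\mathfrak{m}$ with independent differentials at $0$ extend to global homogeneous coordinates on $Y$.

If $\pi$ is an isomorphism, then $M=\C^n$. If $\pi$ is a blowup, then every component of its centre is invariant and so contains $0$. The centre is thus connected. Its ideal contains two homogeneous elements with independent differentials at $0$, so it is a coordinate subspace and $M=\Bl_0\C^2\times\C^{n-2}$.

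Suppose now that $\pi$ is a conic bundle over $Y=\C^{n-1}$. Finitely generated graded projective $\C[Y]$-modules have homogeneous bases. Hence $M\subset Y\times\P^2$ is cut out by a homogeneous equation $\sum A_{kl}x_kx_l=0$, where the $x_k$ are homogeneous and $A$ is a symmetric matrix over $\C[Y]$. After a constant homogeneous change of basis, $A(0)=\operatorname{diag}(A_0,0)$ with $A_0$ invertible of size $r\geq1$.

\begin{claim}
After a homogeneous change of basis, $A=\operatorname{diag}(A_0,A')$ with $A'(0)=0$.
\end{claim}
\begin{proof}
The determinant of the upper left block of $A$ is homogeneous and non-zero at $0$, hence constant. We can therefore complete the square to remove the off-diagonal blocks. Write the upper left block as $A_0(I+D)$. The $(k,l)$ entry of $D^j$ lies in $\mathfrak{m}^j$ and has weight $w(x_k)-w(x_l)$, so $D$ is nilpotent. Since $A_0D$ is symmetric, the polynomial substitution $(I+D)^{-1/2}$ turns this block into $A_0$.
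\end{proof}

If $r=3$, then $M=\P^1\times\C^{n-1}$. If $r=2$, then $M=\{xy=hz^2\}$ with $h$ homogeneous and $dh|_0\neq0$. Thus $h$ is a coordinate and $M=\Bl_p(\C\times\P^1)\times\C^{n-2}$. If $r=1$, then
\[
M=\{x^2=ay^2+byz+cz^2\}
\]
with $a,b,c\in\mathfrak{m}$ homogeneous. When their differentials at $0$ are independent, they are coordinates and $M=Q_4\times\C^{n-4}$.

In the remaining case, the image of $dq|_0$ is a pencil of binary quadratics with no common root. Up to scale it contains exactly two squares. The flow of $X$ preserves the pencil, hence the line spanned by each square. We may therefore choose the homogeneous basis $y,z$ so that the pencil is $\langle y^2,z^2\rangle$. Then $b\in\mathfrak{m}^2$, and there are homogeneous coordinates $a,c,\zeta_1,\dots,\zeta_{n-3}$ on $Y$. By homogeneity of the equation, $b$ is zero or has weight
\[
w:=\tfrac12(w(a)+w(c)).
\]

\begin{claim}\label{fourthirds}
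$w\leq\frac43$.
\end{claim}
\begin{proof}
Let $Z\subset M$ be an irreducible $X$-invariant subvariety of dimension $d$, and let $h\in\mathfrak{m}$ be homogeneous with $h|_Z\not\equiv0$. Since $X$ is tangent to $Z$, we have $i\partial f\wedge\bar\partial\log|h|^2\wedge\omega^{d-1}=\frac{w(h)}{d}\omega^d$ on $Z$. Let $\chi$ be a smooth function that vanishes for large arguments. The Poincar\'e-Lelong formula and an integration by parts give
\[
\int_{\operatorname{div}(h|_Z)}\chi(f)\,\omega^{d-1}=-\frac{w(h)}{2\pi d}\int_Z\chi'(f)\,\omega^d.
\]
As $\pi$ is equidimensional, we can apply this to the $n-1$ coordinates of $Y$ in turn. The final cycle is supported on the line $L=\pi^{-1}(0)_{\mathrm{red}}$. So $\int_L\chi(f)\,\omega$ is a fixed positive multiple of $(-1)^{n-1}\int_M\chi^{(n-1)}(f)\,\omega^n$. By dominated convergence we may take $\chi(f)=e^{-\lambda f}$ with $\lambda>0$, and obtain
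\[
\int_Le^{-\lambda f}\omega=\mathrm{const}\cdot\lambda^{n-1}\int_Me^{-\lambda f}\omega^n.
\]
Take the logarithmic derivative at $\lambda=1$ and use \eqref{futaki}. Since $e^{-f}$ decreases with $f$,
\begin{equation}\label{mean}
-(n-1)=\frac{\int_Lfe^{-f}\omega}{\int_Le^{-f}\omega}\leq\frac{\int_Lf\,\omega}{\int_L\omega}.
\end{equation}

The function $f|_L$ is either constant or the Hamiltonian of a rotation with poles $[0:1:0]$ and $[0:0:1]$. In the second case it pushes $\omega|_L$ forward to a uniform measure on an interval. In both cases, the right side of \eqref{mean} is the average of the values of $f$ at these two points.

At a zero of $X$, we have $-f=\Delta f$, which is the sum of the weights of local homogeneous coordinates. At $[0:1:0]$ we use $x/y$, $z/y$, $c$, and the $\zeta_k$. The first two have weights $\frac12w(a)$ and $\frac12(w(a)-w(c))$, so the sum is $w(a)+\frac12w(c)+\sum w(\zeta_k)$. At $[0:0:1]$ the roles of $a$ and $c$ are exchanged. By \eqref{mean} and Lemma \ref{gap},
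\[
n-1\geq\tfrac32w+\sum w(\zeta_k)\geq\tfrac32w+n-3.\qedhere
\]
\end{proof}

By Lemma \ref{gap}, a non-zero homogeneous element of $\mathfrak{m}^2$ has weight at least $2$. Claim \ref{fourthirds} therefore forces $b=0$, and $M=Q_3\times\C^{n-3}$. This proves Theorem \ref{A}.

\section{Proof of Theorem \ref{B}}\label{proofB}

\subsection{Set-up}
Fix $n\in\{3,4\}$ and write $Q=Q_n$, $V=V_n$, and
\[
m=n-1=\dim V,\qquad\kappa=m-\tfrac12,\qquad\tau=m/\kappa.
\]
Let $G=SU(2)$ if $m=3$, and let $G$ be the normaliser of the diagonal circle in $SU(2)$ if $m=2$. This group acts on $(y,z)$, on $V$, and hence on $Q$. The action commutes with the circle action $(q,[x:y:z])\mapsto(\lambda^2q,[\lambda x:y:z])$, whose fixed set is the line $L=\{q=0\}$. A function on $Q$ is called \emph{invariant} if it is $S^1\times G$-invariant. Forgetting $x$ exhibits $Q$ as the double cover of $\P^1\times V$ branched along the smooth hypersurface $\{q(y,z)=0\}$.

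Fix a $G$-invariant hermitian norm on $V$, and set $t=\log|q|^2$ and $S=\P^1\times\P(V)$. Then $(Q\setminus L)/S^1=S\times\R$. We write $\partial_t$ for the real holomorphic vector field on $Q$ whose time $c$ flow is the action of $\lambda=e^{c/4}$, and denote derivatives along it by dots. On $S$, define
\begin{gather*}
\alpha=\ddb\log(|y|^2+|z|^2),\qquad\beta=\ddb\log|q|^2,\qquad\omega_s=\alpha+s\beta\quad(s>0),\\
B=\frac{|q(y,z)|}{|q|(|y|^2+|z|^2)}.
\end{gather*}
Note that $\omega_s^m=ms^{m-1}\alpha\wedge\beta^{m-1}$. Let $\mu_0$ and $\mu$ be the probability measures proportional to $\omega_s^m$ and $B^{-1}\omega_s^m$. Then $d\mu/d\mu_0\in L^{3/2}(\mu_0)$.

On $Q$ we have $|q|B=|x|^2/(|y|^2+|z|^2)$. So the pullback of $(|q|B)^{-1}\alpha\wedge d\!\vol_V$ is a smooth positive volume form on $Q$ with Ricci form $\alpha$. We take the multiple $\Omega$ of it whose pushforward to $S\times\R$ is $e^{\kappa t}\,d\mu\,dt$.

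For an invariant function $\varphi$, set $\omega_\varphi=\alpha+\ddb\varphi$. If $\omega_\varphi>0$ and
\begin{equation}\label{goal}
e^{-\tau\dot\varphi}\omega_\varphi^n=\mathrm{const}\cdot e^{-\varphi}\Omega,
\end{equation}
then $\omega_\varphi$ satisfies \eqref{soliton} with $f=\tau(\dot\varphi-\kappa)$ and $X=2\tau\partial_t$. We seek a complete solution of \eqref{goal}.

\subsection{A Moser-Trudinger inequality}
Let $\cP_s$ be the set of continuous $G$-invariant $\omega_s$-psh functions on $S$, and write $E_s=E_{\omega_s}$ and $\bar u=\int u\,d\mu_0$. We first collect some elementary estimates.

\begin{lemma}\label{basic}
Let $u\in\cP_s$ and let $I\subset(0,\infty)$ be a compact interval.
\begin{enumerate}
\item $E_s(u)\leq\bar u\leq\sup u\leq\bar u+C(1+s)$, with $C$ independent of $s$ and $u$.
\item If $u\leq0$ and $s'\geq s$, then $E_{s'}(u)\geq(s'/s)^2E_s(u)$.
\item There are $a_0,C>0$ such that $\int e^{-a_0(u-\bar u)}d\mu\leq C$ whenever $s\leq\kappa+1$.
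\item If $s\in I$, $\sup u\leq A$, and $E_s(u)\geq-A$, then $\int e^{-3u}d\mu\leq C(I,A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the concavity of $E_s$ and Green's formula for $\omega_1$.

For (ii), let $\lambda=s'/s$ and $\widehat{E}_\theta=E_\theta\int\theta^m$. As $u\leq0$, the definition shows that $\widehat{E}_\theta(u)$ decreases when $\theta$ increases. Hence
\[
\widehat{E}_{\omega_{s'}}(u)\geq\widehat{E}_{\lambda\omega_s}(u)=\lambda^{m+1}\widehat{E}_{\omega_s}(u/\lambda)\geq\lambda^{m+1}\widehat{E}_{\omega_s}(u).
\]
Now divide by $\int\omega_{s'}^m=\lambda^{m-1}\int\omega_s^m$.

Part (iii) is the uniform Skoda theorem \cite{GZ} combined with H\"older's inequality. For (iv), let $s'=\max I$. By (ii), $u-\sup u$ lies in a set of the form $\{\sup v=0,\ E_{s'}(v)\geq-C\}$. This set is $L^1$-compact and its elements have zero Lelong numbers, so the uniform Skoda theorem applies with any exponent \cite{GZ}. Finally, $\sup u\geq-A$ by (i).
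\end{proof}

The next estimate is where the geometry of $Q$ enters.

\begin{prop}\label{MT}
Let $s>0$ be rational and let $0<\delta<\min\{2,m/s\}$. Then there exists $C$ such that $\int_Se^{-\delta u}d\mu\leq Ce^{-\delta E_s(u)}$ for all $u\in\cP_s$.
\end{prop}
\begin{proof}
Let $p$ be a large integer with $ps\in\Z$, to be fixed independently of $u$. Set $p_1=p-2$, $p_2=ps-m$, and
\[
H=H^0(S,K_S+\cO(p,ps))=H^0(S,\cO(p_1,p_2)),\qquad N=\dim H.
\]
The hermitian form $\int|\sigma|^2e^{-pu}d\mu_0$ is $G$-invariant. So $H$ is a sum of irreducible $G$-modules, orthogonal for both this form and the $L^2(\mu_0)$-form, on each of which the two forms are proportional. Choose an $L^2(\mu_0)$-unit vector $\sigma$ in each summand, let $N_\sigma$ be the dimension of that summand, and put $F=\prod_\sigma|\sigma|^{2N_\sigma/N}$. By H\"older's inequality and Theorem \ref{berman},
\[
\int_SFe^{-pu}d\mu_0\leq\prod_\sigma\left(\int_S|\sigma|^2e^{-pu}d\mu_0\right)^{N_\sigma/N}\leq e^{-pE_s(u)}.
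\]
A second use of H\"older's inequality gives, for any open $U\subset S$,
\begin{equation}\label{local}
\int_Ue^{-\delta u}d\mu\leq Ce^{-\delta E_s(u)}\left(\int_UF^{-\frac{\delta}{p-\delta}}B^{-\frac{p}{p-\delta}}d\mu_0\right)^{1-\frac\delta p}.
\end{equation}
By compactness and $G$-invariance, it suffices to bound the last integral, independently of $u$, near one point of each $G$-orbit.

\emph{Step 1: the choice of the vectors $\sigma$.} On the chart where $z\neq0$ and $q(1,0)\neq0$, write
\[
q=(y-\xi z)^2-\vartheta z^2,\qquad\eta=y/z-\xi,
\]
with $\xi=0$ if $m=2$, and trivialise $\cO(p_1,p_2)$ by $z^{p_1}q(1,0)^{p_2}$. On the double cover $\vartheta=\zeta^2$, the function $B$ is locally comparable to $|\eta^2-\zeta^2|$, and $\mu_0$ is comparable to $|\zeta|^2$ times Lebesgue measure. We shall choose each $\sigma$ to be a homogeneous polynomial in $(\eta,\zeta)$ that is even in $\zeta$. Those of degree $d$ will form an orthonormal basis of a subspace $P_d\subset H$ independent of $u$, and $N_\sigma=N_d$ will depend only on $d$.

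If $m=3$, take highest weight vectors for the unipotent group $y\mapsto y+cz$. These have the required form, and $N_d=p_1+2p_2-2d+1$. Filter $H$ by the order of vanishing $a$ along the invariant divisor $\{\vartheta=0\}$, which is the product of $\P^1$ with a conic. The graded pieces are $\operatorname{Sym}^{p_1}\C^2\otimes\operatorname{Sym}^{2p_2-4a}\C^2$. By the Clebsch-Gordan formula, $P_d$ has a basis whose terms of lowest order in $\zeta$ are the monomials $\zeta^{2a}\eta^l$ with $2a+l=d$ and
\[
0\leq2a\leq p_2,\qquad0\leq l\leq\min\{p_1,2p_2-4a\}.
\]

If $m=2$, then $H$ has the basis $\zeta^{2a}\eta^l$ with $0\leq a\leq p_2$ and $0\leq l\leq p_1$. The weight spaces of the circle in $G$ are given by $2a+l=d$, and the other component of $G$ exchanges $d$ and $p_1+2p_2-d$. We take the weight vectors with $d\leq p_2+\frac12p_1$, and keep only the indices $(a,l)$ in this range. Then $N_d=2$, except that $N_d=1$ when equality holds.

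In both cases, give the index $(a,l)$ the probability $N_{2a+l}/N$ and denote averages by $\langle\cdot\rangle$. We claim that as $p\to\infty$,
\begin{equation}\label{averages}
\langle l\rangle\leq\frac p2,\qquad\langle d\rangle\leq p\left(\frac12+\frac sm\right)+o(p).
\end{equation}
The first inequality holds because, for fixed $a$, the probability is a non-increasing function of $l\in[0,p_1]$. If $m=3$, the distribution of $a$ is proportional to $2p_2-4a+1$, so $\langle2a\rangle=\frac13p_2+o(p)$. If $m=2$, then $\langle d\rangle$ is the uniform average of $p_2+\frac12p_1-|2a-p_2+l-\frac12p_1|$ over the full rectangle. Averaging first in $l$, we see that the mean of the absolute value is at least the mean of $|2a-p_2|$, which is $\frac12p_2+o(p)$. This proves \eqref{averages}.

\emph{Step 2: integrability on the chart.} Each $\sigma$ is a product of linear forms in $(\eta,\zeta)$. Let $\Lambda\neq\{\zeta=0\}$ be a line through the origin of this plane. Among bases of $P_d$, the sum of the orders of vanishing along $\Lambda$ is largest for any basis adapted to the filtration by this order. Two filtrations admit a common adapted basis, so we may take this basis to be adapted to the order along $\{\zeta=0\}$ as well. An element of $P_d$ divisible by $\zeta^{2a}$ vanishes along $\Lambda$ to order at most $l=d-2a$. If $\Lambda=\{\eta=\pm\zeta\}$, the order is at most $l/2$, by evenness. Consequently,
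\[
\sum_\sigma\frac{N_\sigma}{N}\operatorname{ord}_\Lambda\sigma\leq\frac p2,\qquad\text{and this sum is at most $\frac p4$ if $\Lambda=\{\eta=\pm\zeta\}$.}
\]

On the double cover, the last integrand in \eqref{local} is locally comparable to a finite product $\prod_\Lambda|\ell_\Lambda|^{-2c_\Lambda}$ times Lebesgue measure, where $\ell_\Lambda$ is a linear form defining $\Lambda$. The Jacobian contributes $-1$ to $c_{\{\zeta=0\}}$, and $B$ contributes $\frac12+o(1)$ to each $c_{\{\eta=\pm\zeta\}}$. Thus, up to errors $o(1)$ that are independent of $u$,
\[
c_{\{\eta=\pm\zeta\}}\leq\frac12+\frac\delta4,\qquad c_{\{\zeta=0\}}\leq\frac\delta2+\frac{\delta s}m-1,\qquad\sum_\Lambda c_\Lambda\leq\frac\delta2+\frac{\delta s}m,
\]
and $c_\Lambda\leq\delta/2$ for every other line. For large $p$ we obtain $c_\Lambda<1$ for all $\Lambda$ and $\sum c_\Lambda<2$. Blowing up the origin of the plane shows that the integrand is locally integrable, and that it remains so when its exponents are increased slightly.

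The bound is uniform in $u$. Indeed, the orthonormal bases of the spaces $P_d$ form a compact set, on which the psh weight of the integrand depends continuously in $L^1_{\mathrm{loc}}$. By \cite[Theorem 0.2]{DK}, if $\phi_k\to\phi$ in $L^1_{\mathrm{loc}}$ are psh and $e^{-(1+\eps)\phi}$ is locally integrable, then $e^{-\phi_k}\to e^{-\phi}$ in $L^1_{\mathrm{loc}}$.

\emph{Step 3: the remaining orbit.} The chart meets every $G$-orbit, except for the orbit of $([1:0],[y^2])$ when $m=2$. At this point $B\neq0$, and the circle in $G$ acts on the coordinates $z/y$ and $\vartheta$ with weights of opposite sign. Every weight vector is therefore locally a monomial times a unit. We use \eqref{local} with $\sigma$ running through a full orthonormal basis of weight vectors that diagonalises the hermitian form, and with $N_\sigma=1$. The average orders of a basis along the two axes are at most those of the monomial basis, namely $p_1/2$ and $p_2/2$. Since $\delta<2$ and $\delta s<2$, the integral is finite for large $p$. It is uniformly bounded as in Step 2.
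\end{proof}

Let $\nu$ be the probability measure $\frac{\tau^m}{(m-1)!}s^{m-1}e^{-\tau s}ds$ on $(0,\infty)$. Its barycentre is $\kappa$. Set $\gamma_0(s)=\max\{\frac12,\frac sm\}$ and write $a_+=\max\{a,0\}$. Then
\begin{equation}\label{lessthanone}
\int\gamma_0\,d\nu=1-\frac1{2m}\left(1-\int(m-2s)_+\,d\nu\right)<1,
\end{equation}
because discarding the factor $e^{-\tau s}$ bounds the last integral by $\frac{16}{27}$ if $m=2$ and by $\frac{729}{1000}$ if $m=3$. Fix $c_0>0$ such that $\gamma:=\gamma_0+c_0$ still satisfies $\int\gamma\,d\nu<1$.

\begin{lemma}\label{MT2}
Given $\eps>0$ and a compact interval $I\subset(0,\infty)$, there exists $C$ such that for all $s\in I$ and all $u\in\cP_s$ with $\bar u\leq0$,
\[
\gamma(s)\log\int_Se^{-u/\gamma(s)}d\mu\leq-(1+\eps)E_s(u)+C.
\]
\end{lemma}
\begin{proof}
Since $\sup u\leq C$, it is enough to treat the case $\sup u=0$. There is a finite set of rationals containing, for each $s\in I$, some $s'\geq s$ with $(s'/s)^2\leq1+\eps$ and $\gamma_0(s')+\frac12c_0\leq\gamma(s)$. The left side does not decrease when $\gamma(s)$ is replaced by this smaller number. Now apply Proposition \ref{MT} at $s'$, followed by Lemma \ref{basic}(ii).
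\end{proof}

\subsection{The approximating orbifolds}
For an integer $j\geq1$, set $k_j=\kappa+j$ and consider $\Z_{2j}\subset S^1$. The element $-1$ is the covering involution of $Q\to\P^1\times V$. So $(Q\setminus L)/\Z_{2j}$ is a $\C^*$-bundle over $S$, with an orbifold structure of order two over $\{B=0\}$. For a linear form $\ell$ on $V$, a local fibre coordinate is $w=\ell(q)^{-j}$, and $|w|^2e^{jt}$ is a smooth positive function on an open subset of $S$. Adding the divisor $\{w=0\}$ compactifies $Q/\Z_{2j}$ to an orbifold $Z_j$, to which $\partial_t$ and the group actions extend. We regard invariant objects as living on $Q$ or on $Z_j$ as convenient, but always integrate over $Q$.

\begin{lemma}
There are smooth invariant functions $\psi_j$ on $Q$ such that $\omega_{\psi_j}$ extends to a K\"ahler form on $Z_j$, $e^{-\psi_j}\Omega$ extends to a smooth positive volume form on $Z_j$, and
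\[
\int e^{-\psi_j}\Omega=1,\qquad|\psi_j-k_jt_+|\leq C,
\]
with $C$ independent of $j$.
\end{lemma}
\begin{proof}
Consider
\[
\frac{k_j}{j}\log(1+e^{jt})+\eps_1\chi_1(t)+\eps_2\chi_2(t)B.
\]
Here $\chi_1=e^t$ for $t\ll0$ and $\chi_1=0$ for $t\gg0$, while $\chi_2>0$ equals $e^{t/2}$ for $t\ll0$ and $1$ for $t\gg0$. With the first term alone, we get a form on $\P^1\times V$ that is positive off $\{q=0\}$ and extends positively across $\{w=0\}$. A small $\eps_1>0$ makes it positive along $\{q=0\}$. Its pullback to the double cover degenerates only along $\{x=0\}$, in the kernel of the differential of the covering map. In an orbifold chart, $\chi_2B$ is a smooth positive multiple of the squared modulus of a defining function of this divisor. So a small $\eps_2>0$ removes the degeneracy.

Near $\{w=0\}$, our function differs from $k_jt$ by a smooth function. Also $e^{-k_jt}\Omega$ is a smooth positive volume form there, since $k_j-\kappa=j$. For small $\eps_1,\eps_2$, the function is within $(1+\kappa)\log2+1$ of $k_jt_+$. Finally, $\int e^{-k_jt_+}\Omega=\kappa^{-1}+j^{-1}$, so the constant needed to normalise the integral is bounded.
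\end{proof}

Let $\cH_j$ be the set of invariant $\varphi$ with $\varphi-\psi_j\in C^\infty(Z_j)$ and $\omega_\varphi>0$ on $Z_j$. For such $\varphi$ we have $\ddot\varphi>0$ off $L$, and $\dot\varphi$ increases from $0$ to $k_j$ as $t$ runs through $\R$. Define functions on $S$ by
\[
u_s=\min_{t\in\R}\,(\varphi(\cdot,t)-st),\qquad0<s<k_j,\qquad\text{so that}\qquad\varphi=\sup_s\,(u_s+st).
\]

Locally, write $\alpha=\ddb h_1$, $\beta=\ddb h_2$, and $t=\zeta+\bar\zeta+h_2$, where $\zeta=\log\ell(q)$. The Legendre transform of the potential $h_1+\varphi$ in the variable $\zeta+\bar\zeta$ is $h_1+sh_2+u_s$. Its complex Hessian is the Schur complement of the entry $\ddot\varphi$ in the complex Hessian of $h_1+\varphi$. It follows that $u_s\in\cP_s$. It also follows that the map $(\cdot,t)\mapsto(\cdot,\dot\varphi)$ pushes $\omega_\varphi^n$ forward to a dimensional constant times $(\omega_s+\ddb u_s)^m\,ds$. The set $\{B=0\}$ causes no difficulty here, because $u_s$ is continuous.

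Let $\nu_j$ be the probability measure on $(0,k_j)$ proportional to $s^{m-1}e^{-\tau_js}ds$, with $\tau_j$ chosen so that its barycentre is $\kappa$. The barycentre is strictly decreasing in the exponent, so $\tau_j$ is unique and $\tau_j\to\tau$. Define
\[
\MA(\varphi)=c_je^{-\tau_j\dot\varphi}\omega_\varphi^n,\qquad E(\varphi)=\int E_s(u_s)\,d\nu_j(s),
\]
where $c_j$ makes $\MA(\varphi)$ a probability measure. By the previous paragraph, $c_j$ is independent of $\varphi$ and has a positive limit, and $\dot\varphi$ has distribution $\nu_j$ under $\MA(\varphi)$.

If $\varphi'\in\cH_j$ has transform $u'_s$, then $u_s-u_s'\geq\varphi-\varphi'$ at the points where $\dot\varphi=s$. The concavity of $E_s$ therefore gives
\begin{equation}\label{concave}
E(\varphi)-E(\varphi')\geq\int(\varphi-\varphi')\MA(\varphi).
\end{equation}
Exchanging $\varphi$ and $\varphi'$ shows that $\MA$ is the derivative of $E$.

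The \emph{translate} $\varphi^c=\varphi(\cdot,t+c)-\kappa c$ lies in $\cH_j$ and has transform $u_s+(s-\kappa)c$. Thus $E(\varphi)$ and $\int e^{-\varphi}\Omega$ are unchanged by translation.

\subsection{A priori estimates}
From now on $j$ is large.

\begin{prop}\label{coercive}
Given $A$, there are constants $C,C_1,C_2,\dots$, independent of $j$, with the following property. If $\varphi\in\cH_j$ satisfies $E(\varphi)\geq-A$ and $\int e^{-\varphi}\Omega\geq1$, then some translate of $\varphi$ satisfies
\begin{equation}\label{bounds}
\varphi^c\leq C+k_j(t+C)_+,\qquad\int e^{-3(\varphi^c-\psi_l)}e^{-\psi_l}\Omega\leq C_l\quad(1\leq l\leq j).
\end{equation}
\end{prop}
\begin{proof}
The function $s\mapsto\bar u_s$ is concave. Translate $\varphi$ so that its maximum $a_*$ is attained at $s=\kappa$, and let $u_s$ now denote the transform of $\varphi-a_*$. Then
\[
E_s(u_s)\leq\bar u_s\leq0=\bar u_\kappa,\qquad\cJ:=-\int E_s(u_s)\,d\nu_j=a_*-E(\varphi)\geq0.
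\]
The function $\bar u_s$ is monotone on each side of $\kappa$, and the $\nu_j$-masses of $(0,\kappa-1)$ and $(\kappa+1,k_j)$ are bounded below. Hence $-\bar u_{\kappa\pm1}\leq C_0\cJ$ for a uniform constant $C_0$.

We choose three parameters, independently of $j$. By the choice of $\gamma$, there is $\eps\in(0,\frac14)$ with $\int\gamma\,d\nu_j+4\eps/a_0\leq1$ for all large $j$. Next take $\eps'\in(0,\eps]$ with $\eps'C_0\leq\eps$. Finally, take a compact interval $I\subset(0,\infty)$ such that for all large $j$,
\[
\nu_j(I)\geq1-\eps,\qquad\left|\int_I(s-\kappa)\,d\nu_j\right|\leq\frac{\eps'}2.
\]
Let $\nu'=(1-3\eps)\nu_j|_I$ and $\eps''=1-\nu'(I)-\eps'$. Then $\eps''>0$ and $\eps'+\eps''\leq4\eps$.

Average the inequality $\varphi-a_*\geq u_s+st$ against the probability measure made up of $\nu'$, a mass $\eps''$ at $\kappa$, and a mass $\eps'$ at $\kappa\pm1$. For $\pm t\geq0$, this gives
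\[
\varphi-a_*-\kappa t\geq U_\pm+\frac{\eps'}2|t|,\qquad U_\pm:=\int u_s\,d\nu'+\eps''u_\kappa+\eps'u_{\kappa\pm1}.
\]
Apply H\"older's inequality with the weights $\gamma\,d\nu'$, $\eps''/a_0$, and $\eps'/a_0$, whose total is at most one. By Lemmas \ref{MT2} and \ref{basic}(iii),
\[
\log\int_Se^{-U_\pm}d\mu\leq(1+\eps)(1-3\eps)\cJ+\eps'C_0\cJ+C\leq(1-\eps)\cJ+C.
\]
Integrating in $t$, we find that
\[
0\leq\log\int e^{-\varphi}\Omega\leq-a_*+(1-\eps)\cJ+C\leq A-\eps\cJ+C.
\]
This bounds $\cJ$ and bounds $a_*$ from above. Also $a_*\geq\cJ-A\geq-A$.

The first estimate in \eqref{bounds} now follows from $\varphi-a_*=\sup_s(u_s+st)$ and $u_s\leq C(1+s)$. For the second, the intervals $[\frac18,\frac14]$ and $[k_l-\frac14,k_l-\frac18]$ have $\nu_j$-mass bounded below in terms of $l$. They therefore contain points $s_1$ and $s_2$ respectively at which $E_s(u_s)\geq-C(l)$. By Lemma \ref{basic}(iv), $\int e^{-3u_s}d\mu\leq C(l)$ at both points. Using $s_1$ for $t<0$ and $s_2$ for $t>0$, we obtain
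\[
\int e^{-3\varphi+2\psi_l}\Omega\leq C(l)\left(\int_{-\infty}^0e^{(\kappa-3s_1)t}dt+\int_0^\infty e^{(\kappa+2k_l-3s_2)t}dt\right).
\]
This is bounded, because $\kappa-3s_1\geq\frac34$ and $\kappa+2k_l-3s_2\leq\frac34-l\leq-\frac14$.
\end{proof}

We turn the integral bound into a pointwise one by B{\l}ocki's method \cite{Blo}.

\begin{lemma}\label{ABP}
Let $1\leq l\leq j$, $r\in[0,1]$, $\varphi\in\cH_j$, and $v=\varphi-\psi_l$. If $\MA(\varphi)=e^{-rv}e^{-\psi_l}\Omega$ and $\int e^{-3v}e^{-\psi_l}\Omega\leq A$, then $v\geq-C(l,A)$.
\end{lemma}
\begin{proof}
View $v$ on $Z_l$. It is smooth if $l=j$. Otherwise it is smooth off the added divisor and tends to $+\infty$ there. So $v$ has a minimum $v_0$, which we may assume is negative. Using a fixed finite atlas, work on a ball of fixed size in an orbifold chart, centred at a minimum point and rescaled to be $\{|\mathbf{z}|\leq1\}$. Fix $\eps=\eps(l)>0$ with $\eps\,\ddb|\mathbf{z}|^2\leq\omega_{\psi_l}$, and let $\hat v=v+\eps|\mathbf{z}|^2$.

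For each real linear function $\xi$ of norm at most $\eps/2$, the function $\hat v-\xi$ attains its minimum at an interior point where $v$ is smooth. Let $P$ be the set of all such points. On $P$ we have $v\leq v_0+\eps$, $|dv|\leq3\eps$, and $D^2\hat v\geq0$. In particular $\dot\varphi=\dot\psi_l+\dot v\leq C(l)$ and $0\leq\ddb\hat v\leq\omega_\varphi$ on $P$. A non-negative real Hessian satisfies $\det D^2\hat v\leq C(\det\hat v_{a\bar b})^2$, so the equation gives $\det D^2\hat v\leq Ce^{-2v_0}$ on $P$. Since $d\hat v(P)$ contains a ball of radius $\eps/2$,
\[
\eps^{2n}\leq C\int_P\det D^2\hat v\leq Ce^{-2v_0}\vol(P)\leq CAe^{v_0}.\qedhere
\]
\end{proof}

\begin{prop}\label{compact}
For each large $j$, there exists $\varphi_j\in\cH_j$ with $\MA(\varphi_j)=e^{-\varphi_j}\Omega$ and
\begin{equation}\label{twosided}
\varphi_j\leq C\quad\text{on }\{t\leq-C\},\qquad\varphi_j\geq\psi_l-C_l\quad(1\leq l\leq j),
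\end{equation}
where the constants are independent of $j$.
\end{prop}
\begin{proof}
Fix $j$ and write $\psi=\psi_j$. On $Z_j$, the equation
\[
\MA(\varphi_r)=e^{-rv_r}e^{-\psi}\Omega,\qquad\varphi_r=\psi+v_r,
\]
is \eqref{path} with $\xi=\tau_j\partial_t$. Let $v_r$, $r\in[0,r_*)$, be the family of Theorem \ref{TZ}. Differentiating $\int e^{-rv_r}e^{-\psi}\Omega=1$ gives $\int(v_r+r\partial_rv_r)\MA(\varphi_r)=0$. By \eqref{concave},
\[
\frac{d}{dr}\Big(r\big(E(\varphi_r)-E(\psi)\big)\Big)=E(\varphi_r)-E(\psi)-\int v_r\MA(\varphi_r)\geq0.
\]
Hence $E(\varphi_r)\geq E(\psi)\geq-A$, where $A$ is independent of $j$ because $\psi\geq k_jt_+-C$. Jensen's inequality gives $\int e^{-\varphi_r}\Omega\geq1$. So \eqref{bounds} holds for a translate of $\varphi_r$, with parameter $c=c(r)$.

We next bound $c(r)$ for $r\geq r_*/2$, adapting an argument of \cite{WZ04}. The barycentre condition and an integration by parts in $t$ give respectively
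\[
\int(\dot\varphi_r-\kappa)\MA(\varphi_r)=0,\qquad\int(r\dot\varphi_r+(1-r)\dot\psi-\kappa)\MA(\varphi_r)=0.
\]
As $r<1$, it follows that $\int\dot\psi\,\MA(\varphi_r)=\kappa$. On the other hand, H\"older's inequality and \eqref{bounds} with $l=j$ give
\[
\int_{\{|t-c|>R\}}\MA(\varphi_r)\leq\left(\int_{\{|t|>R\}}e^{-\varphi_r^c}\Omega\right)^r\leq C_j^{r/3}\left(\int_{\{|t|>R\}}e^{-\psi}\Omega\right)^{2r/3}.
\]
The right side tends to zero as $R\to\infty$, uniformly in $r\geq r_*/2$. If $c(r)$ tended to $+\infty$ or $-\infty$ along a sequence, then $\int\dot\psi\,\MA(\varphi_r)$ would tend to $k_j$ or $0$. Neither equals $\kappa$, so $c(r)$ is bounded.

Thus \eqref{bounds} holds for $\varphi_r$ itself, with constants depending on $j$. The first estimate bounds $v_r$ from above, and Lemma \ref{ABP} with $l=j$ bounds it from below. Theorem \ref{TZ} now yields a solution $\varphi$ with $r=1$. It satisfies $E(\varphi)\geq-A$ and $\int e^{-\varphi}\Omega=1$. Its translates solve the same equation, and we let $\varphi_j$ be the one given by Proposition \ref{coercive}. Then \eqref{twosided} follows from \eqref{bounds} and Lemma \ref{ABP} with $r=1$.
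\end{proof}

\subsection{Completion of the proof of Theorem \ref{B}}
Write $\omega_j=\omega_{\varphi_j}$ and $\mathcal{D}_j=\Delta_{\omega_j}-\tau_j\partial_t$. Differentiating the equation for $\varphi_j$ along $\partial_t$ gives $\mathcal{D}_j\dot\varphi_j+\dot\varphi_j-\kappa=0$. The metric $\omega_j$ is a soliton on the compact orbifold $Z_j$, with potential $\tau_j\dot\varphi_j$. Its scalar curvature $R_j=n-\tau_j\Delta_{\omega_j}\dot\varphi_j$ satisfies $\mathcal{D}_jR_j=R_j-|\rho_{\omega_j}|^2$, so $R_j\geq0$ by the maximum principle. In other words,
\begin{equation}\label{gradient}
\tau_j^2\ddot\varphi_j\leq n+\tau_j(\dot\varphi_j-\kappa).
\end{equation}
By \eqref{twosided} and convexity in $t$, both $\varphi_j$ and $\dot\varphi_j$ are uniformly bounded on $\{t\leq-C-1\}$. Integrating \eqref{gradient}, we see that they are uniformly bounded on every compact subset of $Q$.

\begin{claim}
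On each compact subset of $Q$, the metrics $\omega_j$ are uniformly equivalent to $\hat\omega:=\omega_{\psi_1}$.
\end{claim}
\begin{proof}
Let $\Lambda=\tr_{\omega_j}\hat\omega$ and $v=\varphi_j-\psi_1$. Since $Z_1$ is compact, the curvature of $\hat\omega$, the function $\dot\psi_1$, and $|\ddb\dot\psi_1|_{\hat\omega}$ are bounded. The soliton equation gives
\[
\langle\rho_{\omega_j},\hat\omega\rangle_{\omega_j}=\Lambda+\tau_j\dot\Lambda-\tau_j\tr_{\omega_j}\ddb\dot\psi_1.
\]
The Chern-Lu inequality $\Delta_{\omega_j}\log\Lambda\geq\Lambda^{-1}\langle\rho_{\omega_j},\hat\omega\rangle_{\omega_j}-C'\Lambda$ therefore becomes $\mathcal{D}_j\log\Lambda\geq-C-C'\Lambda$. Since $\dot\varphi_j\geq0$, we also have $\mathcal{D}_jv\leq C-\Lambda$. With $A=C'+2$,
\[
\mathcal{D}_j(\log\Lambda-Av)\geq\Lambda-C.
\]
For fixed $j$, as $t\to\infty$ we have $\Lambda=O(e^{jt})$ because $\omega_j$ is K\"ahler on $Z_j$, while $v=(j-1)t+O(1)$. So for $j\geq3$, the function $\log\Lambda-Av$ attains its maximum on $Q$, and $\Lambda\leq C$ there. It follows that $\Lambda\leq Ce^{A(v-\inf v)}$, which is locally uniformly bounded by \eqref{twosided}. The equation bounds $\omega_j^n/\hat\omega^n$ locally from above, and the claim follows.
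\end{proof}

The $\varphi_j$ thus have locally bounded Laplacian, so they are locally bounded in $C^{1,a}$ for every $a<1$. Their Monge-Amp\`ere densities are then locally bounded in $C^{0,a}$. The Evans-Krylov estimate in the form of \cite{Wan} and Schauder theory give local bounds on all derivatives. A subsequence therefore converges smoothly on compact sets to an invariant solution $\varphi$ of \eqref{goal} with $\omega_\varphi>0$.

It remains to prove completeness. By \eqref{twosided}, $\varphi\geq k_lt-C(l)$ for every $l$. For $t>0$, convexity gives $\dot\varphi\geq(\varphi-\varphi(\cdot,0))/t$, so $\dot\varphi\to\infty$ uniformly as $t\to\infty$. Thus $f=\tau(\dot\varphi-\kappa)$ is proper. By \eqref{gradient}, $|\partial f|^2=\tau^2\ddot\varphi\leq f+n$. So $\sqrt{f+n+1}$ is a proper function with bounded gradient, and $\omega_\varphi$ is complete. This proves Theorem \ref{B}.

\section{Proof of Theorem \ref{D}}\label{proofD}

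Let $\phi_j$ be the maps realising the convergence of $(M,g_j(t),x)$ to $N$. After passing to a subsequence, the complex structures $\phi_j^*J$ converge smoothly on compact sets to that of $N$. Let $F$ be the fibre through $x$. Choose a neighbourhood $U$ of $F$ that deformation retracts onto $F$ and lies over a coordinate ball in $Y$.

The parabolic Schwarz lemma gives $\omega(t)\geq c\,\pi^*\omega_Y$ for some $c>0$ \cite[Section 2]{SW}. For compact $K\subset N$, the sets $\pi(\phi_j(K))$ therefore shrink to $\pi(x)$. So for large $j$ we have $\phi_j(K)\subset U$, and $\phi_j^*c_1(M)=c_1(N)$ on $K$.

\begin{claim}
$N$ is one of the five non-flat shrinkers of Corollary \ref{C}.
\end{claim}
\begin{proof}
By \eqref{soliton}, an irreducible compact analytic subset $Z\subset N$ of dimension $d$ has $c_1(N)^d\cdot Z>0$. If $d\geq2$, this contradicts $H^{2d}(U)=0$.
\end{proof}

\emph{Part (i).} The limiting volume is a multiple of $\int_M\pi^*\omega_Y^n$, so it vanishes exactly when $\dim Y=n-1$. We must show that this happens if and only if $N$ is one of the four conic bundles in \eqref{list}.

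Suppose that $N$ is a conic bundle. A smooth fibre $\Gamma$ has $TN|_\Gamma=\cO(2)\oplus\cO^{n-1}$, so $H^1(TN|_\Gamma\otimes\cO(-1))=0$. As in \cite[Section 2.1]{CCD}, the implicit function theorem deforms $\Gamma$, for large $j$, to $\phi_j^*J$-holomorphic spheres that sweep out an open set. Their images lie in $U$, so $\pi$ contracts them. Hence $\dim Y=n-1$.

Conversely, suppose that $\dim Y=n-1$. A general fibre $F'$ is smooth with trivial normal bundle, and its $g(t)$-area is $2\pi(T-t)\,c_1(M)\cdot F'>0$. It is therefore a sphere of $g_j(-1)$-area $4\pi$. The metrics $g_j(-1)$ have uniformly bounded geometry, by the Type I bound and Perelman's non-collapsing theorem. The monotonicity formula then bounds the diameters of these spheres. By Gromov compactness \cite{MS}, a compact curve passes through every point of $N$. This excludes $\Bl_0\C^2\times\C^{n-2}$.

\emph{Part (ii).} By part (i), $N$ is a conic bundle. If $F$ is smooth, then $c_1(M)$ is even on $H_2(U,\Z)$. So $N$ has no singular fibre, and $N=\P^1\times\C^{n-1}$.

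Otherwise, each reduced component of $F$ is a sphere with $c_1=1$ that stays within bounded $g_j(-1)$-distance of $x$. Every compact curve in $N$ has $c_1\geq1$, so there is no bubbling. These spheres therefore subconverge smoothly to lines in singular fibres of $N$. In particular, $N\neq\P^1\times\C^{n-1}$.

Suppose that $F$ is a pair of lines. Both $Q_3$ and $Q_4$ deformation retract onto their central line. If $N$ had one of them as a factor, then the two limit lines would be homologous in a compact subset of $N$. The components of $F$ would then be homologous in $U$, which is false. Hence $N=\Bl_p(\C\times\P^1)\times\C^{n-2}$.

Suppose that $F$ is a double line, with support $\ell$. By \eqref{normal} and semicontinuity, the normal bundle $\cN_\infty$ of the limit line has $H^0(\cN_\infty(-1))\neq0$. So the limit line also supports a double line, and $N$ is $Q_3\times\C^{n-3}$ or $Q_4\times\C^{n-4}$. If $H^1(\cN)\neq0$, then $H^1(\cN_\infty)\neq0$ and $N=Q_3\times\C^{n-3}$. Semicontinuity does not decide the last case, for which we use the flow itself.

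\begin{claim}
If $H^1(\cN)=0$, then $Q_3\times\C^{n-3}$ is not a blow-up limit at $x$.
\end{claim}
\begin{proof}
Let $\cN_+\subset\cN$ be the unique subbundle isomorphic to $\cO(1)$, and set
\[
\cE=(\cN/\cN_+)\otimes K_M^{-1}|_\ell\cong\cO^2\oplus\cO(1)^{n-4}.
\]
With $s=-\log(T-t)$, the metrics $\tilde g(s)=g(t)/(T-t)$ satisfy $\partial_s\tilde g=\tilde g-\operatorname{Ric}(\tilde g)$. They induce $L^2$-inner products on $H^0(\cE)$ and $H^0(\det\cE)$. Let $\Theta(s)$ be the squared Hilbert-Schmidt norm of the fixed linear map
\[
\textstyle\bigwedge^{n-2}H^0(\cE)\to H^0(\det\cE).
\]
Since $\cE$ is globally generated, $\Theta>0$.

Take any sequence $s_j\to\infty$. By the above, we may pass to a subsequence with a blow-up limit $N$, along which $\ell$ converges to the support $\ell_\infty$ of a double line. For both bundles in \eqref{normal} we have $h^0(\cN(-1))=1$ and $h^1(\cE)=0$. Hence $\cN_+$, $\cE$, and $H^0(\cE)$ converge smoothly to the corresponding objects on $\ell_\infty$. If $N=Q_4\times\C^{n-4}$, it follows that $\Theta(s_j)$ has a positive limit.

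Suppose instead that $N=Q_3\times\C^{n-3}$. Then $\cE_\infty=\cO(-1)\oplus\cO(1)^{n-3}$ and all of its sections lie in the second summand, so $\Theta(s_j)\to0$. Centre the Gaussian factor so that $X$ vanishes on $\ell_\infty$. Along this line, $\partial_s\tilde g$ converges to $\operatorname{Hess}f$. By Theorem \ref{B}, its eigenvalues are $0$ on $T\ell_\infty$, and $\frac23$, $\frac43$, and $1$ on the summands $\cO(1)$, $\cO(-2)$, and $\cO^{n-3}$ of $\cN_\infty$. Its trace is $n-1$.

The logarithmic derivative of the inner product on $H^0(\cE)$ therefore tends to the scalar $1+(n-1)=n$. On $H^0(\det\cE)$ it tends to the scalar
\[
\tfrac43+(n-3)+(n-2)(n-1)=(n-2)n+\tfrac13.
\]
Consequently, $\Theta'(s_j)/\Theta(s_j)\to\frac13$.

We have shown that no sequence $s_j\to\infty$ has both $\Theta(s_j)\to0$ and $\Theta'(s_j)\leq0$. So there is $\eps>0$ such that, for large $s$, $\Theta'(s)>0$ whenever $\Theta(s)<\eps$. Hence $\liminf_{s\to\infty}\Theta(s)>0$, and the limit $Q_3\times\C^{n-3}$ cannot occur.
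\end{proof}

This completes the proof of Theorem \ref{D}.

\end{document}
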